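\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\SLE}{\text{SLE}}
\newcommand{\CLE}{\text{CLE}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\GQD}{\mathrm{GQD}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\area}{\mathcal{A}}

\begin{document}

\title{The area and the shape of an $\SLE$ loop\\ of given length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

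\begin{abstract}
We study the $\SLE_\kappa$ loop of natural length one by means of the loop measure from which it is obtained. For every $0<\kappa<8$ we prove Cardy's 1994 prediction that the mean area divided by the mean square radius of gyration equals $\pi(8+\kappa)/(8+2\kappa)$; for the self-avoiding loop this is $4\pi/5$. We deduce the corresponding sum rule for the conformal loop ensembles. Finally, we compute the asphericity of the loop when the central charge is zero. It equals $8/35$ for $\kappa=8/3$ and $49/165$ for $\kappa=6$.
\end{abstract}

\section{Introduction}

Many quantities attached to the Schramm-Loewner evolution ($\SLE$) are known exactly, provided that they are phrased in conformal terms. The classical questions about ring polymers are phrased differently. One fixes the length of a loop and asks how much area it encloses, how far it spreads, and how elongated it is. The Loewner equation is poorly suited to these questions, since it singles out a root and keeps track of capacity instead of length.

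In this paper we answer some of them. Like Kozdron and Lawler~\cite{KL}, we treat $\SLE$ as a measure on whole configurations. Such a measure is left unnormalized, it can be integrated over its marked points, and it obeys simple rules under conformal maps and changes of domain. Conditioning a loop on its length destroys these symmetries. We will therefore apply them first and condition afterwards.

Let us list the properties that we need. Fix $0<\kappa<8$, and set
\[ d=1+\frac\kappa8, \qquad \lambda=\frac{(6-\kappa)(8-3\kappa)}{4\kappa}. \]
For distinct $x,y\in\C$, let $\mu^\#(x,y)$ be two-sided whole-plane $\SLE_\kappa$ between $x$ and $y$. It is a probability measure on pairs of paths, the first from $x$ to $y$ and the second back to $x$. The measure
\[ Q(x,y)=|x-y|^{2d-4}\,\mu^\#(x,y) \]
is the analogue, for interior endpoints, of the two-path measure of~\cite{KL}. The two paths form a loop $\eta$. We write $m_\eta$ for its $d$-dimensional Minkowski content measure and call $\ell=|m_\eta|$ its \emph{length}. Zhan~\cite{Zloop} constructed a $\sigma$-finite measure $\mu$ on unrooted loops, the \emph{$\SLE_\kappa$ loop measure}, and proved the following.

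\begin{itemize}
\item \textbf{Two-Path Decomposition.} Marking two points on the loop gives
\begin{equation}\label{twopath}
\mu(d\eta)\,m_\eta(dx)\,m_\eta(dy)=Q(x,y)(d\eta)\,d^2x\,d^2y .
\end{equation}
\item \textbf{Conformal Covariance.} The measure $\mu$ is invariant under M\"obius transformations. If $f$ is conformal near $\eta$, then $m_{f(\eta)}$ is the image under $f$ of $|f'|^d\,m_\eta$.
\item \textbf{Boundary Perturbation.} For a bounded domain $D$, let
\[ \mu_D(d\eta)=1\{\eta\subset D\}\,\exp\{-\lambda\,\Lambda^*(\eta,\C\setminus D)\}\,\mu(d\eta), \]
where $\Lambda^*$ is the normalized Brownian loop measure~\cite{FL} of the loops that hit both sets. Then $f\circ\mu_D=\mu_{f(D)}$ for every conformal map $f$ of $D$ onto a bounded domain.
\end{itemize}

Taken modulo translations and conditioned on $\ell=1$, the measure $\mu$ becomes a probability measure, whose expectation we denote by $\E$. The observables are these.
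\begin{itemize}
\item The \emph{area} $A$ is the Lebesgue measure of the set of points about which $\eta$ has non-zero winding number.
\item The \emph{gyration tensor} is the covariance matrix of $m_\eta/\ell$. Its eigenvalues are $\Lambda_1\ge\Lambda_2$.
\item The \emph{radius of gyration} $R$ is given by $R^2=\Lambda_1+\Lambda_2$.
\end{itemize}

Using field theory, Cardy~\cite{Cardy1} predicted that the mean area of a long self-avoiding polygon is $4\pi/5$ times its mean square radius of gyration. He gave a version for the loops of the $O(n)$ model and for cluster boundaries as well~\cite{Cardy2}. In terms of $\kappa$ the prediction is
\begin{equation}\label{cardy}
\frac{\E[A]}{\E[R^2]}=\frac{\pi\,(8+\kappa)}{2\,(4+\kappa)} .
\end{equation}
The value $4\pi/5$ agrees with exact enumerations~\cite{Jensen}, but we know of no earlier proof of~(\ref{cardy}) for any $\kappa$. We prove it for all $0<\kappa<8$ in Theorem~\ref{cardythm}.

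Our second result concerns the \emph{asphericity} of Aronovitz and Nelson~\cite{AN} and Rudnick and Gaspari~\cite{RG}. It is known exactly for Brownian paths, and for self-avoiding ones it has been studied by expansions and simulations. Theorem~\ref{asphthm} states that if $\lambda=0$, then
\begin{equation}\label{asph}
\frac{\E[(\Lambda_1-\Lambda_2)^2]}{\E[(\Lambda_1+\Lambda_2)^2]}=\frac{d^2}{(d+1)(d+2)} .
\end{equation}
To our knowledge this formula had not been predicted. Both theorems are about continuum loops; what they suggest for lattice models is left to Section~\ref{latticesect}.

The proof of~(\ref{cardy}) compares each mean with that of $\cp^2$, the square of the logarithmic capacity of $\eta$. We will show that
\[ \E[A]=\frac{4\pi}{4+\kappa}\,\E[\cp^2], \qquad \E[R^2]=\frac1d\,\E[\cp^2]. \]
The second identity comes from differentiating the conformal covariance rule. Differentiating the boundary perturbation rule as well gives~(\ref{asph}). For the first identity we cut a quantum sphere along the loop and integrate out the inside. As in the cascade relation of~\cite{KL}, this weights what remains by the partition function of what was removed.

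Several earlier works are close to ours. Garban and Trujillo Ferreras~\cite{GT} computed the mean area of the filled Brownian loop of given \emph{duration}. Ang, Cai, Sun and Wu~\cite{ACSW} found the law of the ratio of capacity to conformal radius for the $\SLE$ loop, and we borrow their method of comparing a welding with a Liouville field. Integration by parts for $\mu$ along holomorphic vector fields is due to Chavez and Pickrell~\cite{CP} for $\kappa=8/3$, and to~\cite{BJ,GQW} for $\kappa\le4$. It is applied there to coefficients of Riemann maps, whereas we apply it to the length measure. Relations between polymer radii were derived from the stress tensor by Cardy and Saleur~\cite{CS}. A link between the second moment of an occupation measure and the conformal anomaly appears in~\cite{PPS}.

\section{Preliminaries}

\subsection{Shapes}

We write $\rho=\rho_\eta$ for the equilibrium measure of $\eta$ and $\omega=\int z\,\rho(dz)$ for its barycenter. Recall that $\cp\le\diam\le4\cp$. For a measure $M$ we abbreviate $\int G\,dM$ to $M[G]$.

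Since $\mu$ is invariant under translations and dilations, there is a rotation invariant measure $P$ on loops with $\cp=1$ and $\omega=0$ such that
\[ \mu[G]=\int_\C d^2x\int_0^\infty\frac{dr}{r^3}\int G(x+r\eta)\,P(d\eta). \]
Omitting the integral over $x$ defines a measure $\nu$ on loops modulo translations. Put $s=d^{-1}\log\ell$. If $G$ is translation invariant and $G(r\eta)=r^jG(\eta)$, then a change of variables gives
\begin{equation}\label{scaling}
\nu[G\,\chi(s)]=P[G\,\ell^{(2-j)/d}]\int_\R\chi(s)\,e^{(j-2)s}\,ds .
\end{equation}
The loop of length one is accordingly defined by
\[ \E[G]=\frac{P[G\,\ell^{(2-j)/d}]}{P[\ell^{2/d}]} . \]

We will see in Section~\ref{areasect} that $|P|<\infty$. Also, $P[\ell^2]<\infty$ by~(\ref{twopath}), because $|x-y|^{2d-4}$ is locally integrable. Since $2/d<2$, the denominator is finite.

When $j=2$, the mean $\E[G]$ is a fixed multiple of $P[G]$. Ratios of such means are therefore the same whether we fix the length, the capacity, or the diameter.

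\subsection{Quantum surfaces}\label{lqgsect}

Let $0<\gamma<2$, and set
\[ p=\gamma^2/4,\qquad q=\gamma/2+2/\gamma,\qquad k=2\gamma-2q . \]
A field $\phi$ has quantum area $\lim\eps^{\gamma^2/2}e^{\gamma\phi_\eps}d^2z$ and quantum boundary length $\lim\eps^{\gamma^2/4}e^{\gamma\phi_\eps/2}|dz|$. The fields $\phi$ and $\phi\circ g+q\log|g'|$ describe the same quantum surface when $g$ is conformal.

We write $\QS$ and $\QD$ for the infinite measures on quantum spheres and quantum disks, and $\QD(L)$ for the disintegration of $\QD$ over the boundary length. To \emph{mark a point} is to weight by the total quantum area and sample a point from it. Marking two points on the sphere gives $\QS_2$, and marking one on the disk gives $\QD_{1,0}$. We use the following results, in which $C$ denotes positive finite constants.

\begin{itemize}
\item[(Q1)] \cite{AHSloop} Let $\kappa=\gamma^2$. Under $\QS\times\mu$, the pair of surfaces on the two sides of the loop has law $C\int_0^\infty L\;\QD(L)\times\QD(L)\,dL$.

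\item[(Q2)] \cite{AHSint} Embed $\QS_2$ in $(\C,0,\infty)$, and apply a rotation and a dilation chosen from Haar measure. The law of the resulting field is a multiple of $\LF$, the law of
\[ \phi=h-\gamma\log|z|+k\log^+|z|+\xi . \]
Here $h$ is the whole-plane Gaussian free field with average zero on the unit circle, and $\xi$ is independent with law $e^{k\xi}d\xi$.

\item[(Q3)] \cite{ARS} Up to a constant, $\QD_{1,0}$ is the law of the surface $(\Disk,0)$ with field $h-\gamma\log|z|+X$. Here $h$ is the free boundary Gaussian free field with average zero on $\p\Disk$, and $X$ is independent with law $e^{(\gamma-q)X}dX$.

\item[(Q4)] \cite{AG,ARS} We have $|\QD(L)|=CL^{-2-1/p}$. Under the normalized measure, the quantum area is $L^2$ times an inverse gamma variable with shape $1/p$ and scale $1/(4\sin\pi p)$. Its mean is thus $aL^2$, where
\[ a=\frac{p}{4(1-p)\sin\pi p} . \]

\item[(Q5)] \cite{Remy} In (Q3) the boundary length is $L=e^{\gamma X/2}\,Y$, where $Y$ depends only on $h$ and
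\[ E[(Y/2\pi)^t]=\frac{\Gamma(1-tp)}{\Gamma(1-p)^t},\qquad t<1/p . \]
\end{itemize}

For $\kappa=16/\gamma^2\in(4,8)$, disks are replaced by \emph{generalized quantum disks}. These are trees of quantum disks, and they carry a generalized boundary length $T$. We denote their law by $\GQD$. The next three facts are from~\cite{ACSW}; see also~\cite{AHSY}.

\begin{itemize}
\item[(G1)] Under $\mu$, the outer boundary of $\eta$ is distributed as a multiple of the $\SLE_{16/\kappa}$ loop measure.

\item[(G2)] Under $\QS\times\mu$, the components to the left and to the right of the loop form a pair with law $C\int_0^\infty T\;\GQD(T)\times\GQD(T)\,dT$. Moreover $|\GQD(T)|=CT^{-2-p}$, and quantum area scales as $T^{2p}$.

\item[(G3)] Mark a point on a sample of $\GQD$. The disk containing it has law $C\,\QD_{1,0}$. Given this disk, with boundary length $L$, the rest is a Poisson collection of generalized disks attached to its boundary. Their generalized lengths $t_i$ have intensity $CL\,t^{-1-p}dt$ and add up to $T$. Given the lengths, they are independent with the normalized laws $\GQD(t_i)^\#$.
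\end{itemize}

\section{Area and capacity}\label{areasect}

The aim of this section is the following result.

\begin{proposition}\label{areaprop}
For $0<\kappa<8$, the measure $P$ is finite and
\[ P[A]=\frac{4\pi}{4+\kappa}\,|P| . \]
\end{proposition}

Let $\Omega=\Omega(\eta)$ be the union of the bounded components of $\C\setminus\eta$, and let $A^*$ be its area. If $\kappa\le4$, then $A^*=A$. Define a measure on loops of capacity one that separate $0$ from $\infty$ by
\begin{equation}\label{P0}
P_0[G]=\int P(d\eta)\int_{\Omega}G(\eta-x)\,d^2x .
\end{equation}
Then $|P_0|=P[A^*]$, and the restriction of $\mu$ to separating loops is the image of $r^{-1}dr\times P_0$ under $(r,\eta)\mapsto r\eta$.

Now consider $\QS_2\times\mu$ on the event that the loop separates the marked points. Send these points to $0$ and $\infty$, rotate at random, and dilate so that the loop has capacity one. By (Q2), the pair $(\phi,\eta)$ then has law $C\,\LF\times P_0$. Our first step is to normalize the field on the loop instead of on the unit circle.

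\begin{lemma}\label{fieldlemma}
Fix a loop $\eta$ with $\cp=1$ and $0\in\Omega$. Under $\LF$, the variable $X=(\phi,\rho)$ has law $e^{kX}dX$. Given $X$, the quantum area measure on $\Omega$ is distributed as
\[ e^{\gamma X}\,|z|^{-\gamma^2}\,\mathcal{M}(dz), \]
where $\mathcal M$ is the chaos measure with parameter $\gamma$ of a field with covariance $-\log|z-w|$ on $\Omega$, and $E[\mathcal M(dz)]=d^2z$. Moreover, $X$ is the boundary average of the field of the unbounded component, when that component is embedded in $\Disk$ with $\infty$ sent to $0$.
\end{lemma}

\begin{proof}
Let $U(z)=\int\log|z-w|\,\rho(dw)$. Since $\cp=1$, this function vanishes on $\eta\cup\Omega$. In particular $U(0)=0$, so
\[ X=(h,\rho)+kJ+\xi,\qquad J=\int\log^+|z|\,\rho(dz). \]
Both $\rho$ and the uniform measure on the unit circle have logarithmic energy zero. Hence $(h,\rho)$ has variance $2J$, and its covariance with $h(z)$ is $\log^+|z|-U(z)$ plus a constant. We have
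\[ e^{k\xi}=e^{kX}\,\exp\{-k(h,\rho)-k^2J\}, \]
and the last factor has mean one. By Girsanov's theorem, $X$ has the stated law, and given $X$ the field is distributed as
\[ \tilde h-\gamma\log|z|+kU+X,\qquad \tilde h=h-(h,\rho). \]
The covariance of $\tilde h$ is $-\log|z-w|+U(z)+U(w)$. Restricting to $\Omega$ gives the second assertion.

For the last one, let $g(z)=1/z+O(1)$ map $\Disk$ onto the unbounded component. The average of $\phi\circ g+q\log|g'|$ on the circle of radius $t$ is $(\phi,\rho_t)-2q\log t$, where $\rho_t$ is the image under $g$ of the uniform measure on that circle. The energy of $\rho_t-\rho$ is $-\log t$, so these averages tend to $X$ as $t\uparrow1$.
\end{proof}

\subsection{Simple loops ($\kappa<4$)}

Take $\gamma^2=\kappa$, and let $\area$ be the quantum area of $\Omega$. Let $F\ge0$ be a function with $I=\int F(x)e^{kx}dx\in(0,\infty)$. We compute two integrals in two ways.

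By Lemma~\ref{fieldlemma},
\begin{equation}\label{left1}
(\LF\times P_0)[F(X)]=P[A]\,I .
\end{equation}
Next, weighting by $\mathcal M(dx)$ multiplies $\mathcal M$ by $|\cdot-x|^{-\gamma^2}$, again by Girsanov's theorem. Therefore, for every loop of capacity one,
\[ \int_\Omega E\left[\Big(\int_\Omega|z-x|^{-\gamma^2}\mathcal M(dz)\Big)^{-1}\right]d^2x
=E\left[\int_\Omega\frac{\mathcal M(dx)}{\mathcal M(\Omega)}\right]=1 . \]
Combining this with~(\ref{P0}) and Lemma~\ref{fieldlemma}, we get
\begin{equation}\label{left2}
(\LF\times P_0)[F(X)\,e^{\gamma X}/\area]=|P|\,I .
\end{equation}

On the other hand, mark a point on each side of the loop in (Q1). The two sides under $\LF\times P_0$ then have law $C\int L\;\QD_{1,0}(L)\times\QD_{1,0}(L)\,dL$. By Lemma~\ref{fieldlemma}, $X$ is the variable of the same name in (Q3) for the outer disk.

We integrate out the inner disk using (Q4). In~(\ref{left1}) this weights the outer disk by $aL^3|\QD(L)|$. In~(\ref{left2}) the factor $1/\area$ cancels the marking of the inner disk, and the weight is $L|\QD(L)|$. Now substitute $L=e^{\gamma X/2}Y$, and note that
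\[ \gamma-q+\frac\gamma2\Big(1-\frac1p\Big)=k . \]
We obtain, with the same constant $C'\in(0,\infty)$ in both formulas,
\[ P[A]=C'\,a\,E[Y^{1-1/p}],\qquad |P|=C'\,E[Y^{-1-1/p}] . \]
Thus $P$ is finite. By (Q5) and the identity $\Gamma(1+p)\Gamma(1-p)=\pi p/\sin\pi p$,
\begin{align}
\frac{P[A]}{|P|}&=a\,\frac{4\pi^2\,\Gamma(2-p)}{\Gamma(2+p)\,\Gamma(1-p)^2}\notag\\
&=a\,\frac{4\pi(1-p)\sin\pi p}{p\,(1+p)}=\frac{\pi}{1+p} . \label{simpleratio}
\end{align}
Since $p=\kappa/4$, this proves Proposition~\ref{areaprop} for $\kappa<4$.

\subsection{Non-simple loops ($\kappa>4$)}

Take $\gamma^2=16/\kappa$, so that $p=4/\kappa$. The quantities $\cp$ and $A^*$ depend only on the outer boundary. By (G1) and~(\ref{simpleratio}), $P$ is finite and
\begin{equation}\label{filled}
P[A^*]=\frac{\pi}{1+p}\,|P| .
\end{equation}
It remains to show that $P[A]=p\,P[A^*]$.

The loop winds about $0$ exactly when $0$ and $\infty$ are on different sides of it. Under $\LF\times P_0$, the variable $X$ is independent of $\eta$. So $P[A]/P[A^*]$ is the conditional probability, given $0\le X\le1$, that the two marked points are on different sides.

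We compute this probability from (G2) and (G3). Mark the point $\infty$ first, and condition on the disk containing it; this determines $X$. Integrating out the opposite side weights the Poisson collection $(t_i)$ by $T\,|\GQD(T)|=CT^{-1-p}$. The mean area under $\GQD(t)^\#$ is $\bar a\,t^{2p}$ for some $\bar a>0$, which is finite because $|P_0|<\infty$. Hence the masses with which the second point falls on the opposite side, or in another component of the same side, are proportional to
\[ E[T^{p-1}]\qquad\text{and}\qquad E\Big[T^{-1-p}\sum_it_i^{2p}\Big] . \]

By scaling, the ratio of these two numbers does not depend on $L$. We may thus take the intensity to be $p\,t^{-1-p}dt/\Gamma(1-p)$. Then $E[e^{-uT}]=e^{-u^p}$ and $E[T^{-u}]=\Gamma(1+u/p)/\Gamma(1+u)$. The first number is $\Gamma(1/p)/\Gamma(2-p)$. By Mecke's formula, the second is
\[ \frac{p}{\Gamma(1-p)}\,E\int_0^\infty\frac{t^{p-1}\,dt}{(T+t)^{1+p}}
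=\frac{E[T^{-1}]}{\Gamma(1-p)}=\frac{\Gamma(1+1/p)}{\Gamma(1-p)} . \]
They are in the proportion $p:(1-p)$. Therefore $P[A]=\pi p\,|P|/(1+p)$, which proves Proposition~\ref{areaprop} for $\kappa>4$.

\subsection{The case $\kappa=4$}

We pass to the limit $\kappa\uparrow4$ by using loop soups. For $0<c\le1$, let $\Gamma_c$ be the set of outer boundaries of the loops in a Brownian loop soup in $\C$ of intensity $c/2$. We couple these sets so that they increase with $c$. Two loops are in the same \emph{cluster} if a finite chain of intersecting loops joins them. We write $\Fill(K)$ for the complement of the unbounded component of $\C\setminus\overline K$, and apply $\cp$ and $A$ to this set. We need three known facts.

\begin{itemize}
\item The clusters of $\Gamma_c$ are bounded. The intensity of their outer boundaries is a locally finite multiple of $\mu$, for the $\kappa\in(8/3,4]$ with $c=-2\lambda$. See~\cite{KW}, and~\cite{ACSW,BJ} for the identification with $\mu$. In particular, $P$ is finite for $\kappa=4$.
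\item For the Brownian loop soup with $c=1$ in a Jordan domain, no cluster has a closure that meets the boundary, and only finitely many clusters exceed any given diameter~\cite{SW}.
\item Each of these Brownian clusters has finite subclusters whose exteriors converge to its exterior in the Hausdorff metric~\cite[Theorem~4.1]{BCL}.
\end{itemize}

Let $K$ be a cluster of $\Gamma_1$. Fix one of its loops, and for $c$ near $1$ let $K_c$ be the cluster of that loop in $\Gamma_c$. Then $K_c$ increases to $K$. So the closures converge in the Hausdorff metric, and $\cp(K_c)\to\cp(K)$.

We claim that $A(K_c)\to A(K)$ as well. In a large disk, only finitely many loops of $\Gamma_1$ surround $K$. None of them equals the outer boundary of $K$, which has dimension $3/2$ and not $4/3$. So there is a rational polygon $D\supset\Fill(K)$ that contains none of them. Let $K'$ be the Brownian cluster in $D$ that contains the loops giving rise to $K$. If the fillings of two simple loops meet, then the loops intersect or are nested. Induction along chains now shows that each loop of $K'$ lies in the filling of a loop of $K$. Hence $\Fill(K')=\Fill(K)$, and each finite subcluster of $K'$ lies in $\Fill(K_c)$ for $c$ near $1$. The third fact proves the claim.

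Choose a non-zero continuous function $w\ge0$ of the diameter of a set and the center of its bounding box, with compact support in $(0,\infty)\times\C$. For $G=A$ or $G=\cp^2$, put
\[ N_c(G)=\sum_{K}w(K)\,G(K), \]
where the sum is over the clusters of $\Gamma_c$. Scaling shows that the ratio of $E[N_c(A)]$ to $E[N_c(\cp^2)]$ is $P[A]/|P|$. It therefore suffices to prove that $E[N_c(G)]\to E[N_1(G)]$ as $c\uparrow1$.

Every cluster that contributes lies in a fixed disk $W$ and crosses one of finitely many fixed annuli $\{r<|z-x|<2r\}$. The probability that a chain of loops of $\Gamma_1$ in $W$ crosses such an annulus is less than one. Indeed, by the second fact there is an $r'<2r$ such that, with positive probability, no chain in the disk of radius $2r$ goes from radius $r$ to radius $r'$. Independently and with positive probability, no loop in $W$ meets the disk of radius $r'$ and leaves the disk of radius $2r$.

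This has two consequences. First, by the BK inequality, the maximal number of disjoint crossing chains has a geometric tail. So the $N_c(G)$ are dominated by one integrable variable. Second, the event that for every $\eps>0$ the annulus is crossed by a chain of loops of diameter less than $\eps$ is a tail event, and so has probability zero.

Almost surely, then, there is a finite set of loops of $\Gamma_1$ such that every contributing cluster, for every $c$, contains one of them. For $c$ near $1$ these loops are all present and are grouped into clusters as they are at $c=1$. Hence $N_c(G)\to N_1(G)$, and dominated convergence finishes the proof of Proposition~\ref{areaprop}.

\section{The radius of gyration}

\subsection{Differentiating the measure}

Let $\langle\cdot\rangle$ denote the average with respect to $m_\eta/\ell$. Write
\[ \zeta=\langle z\rangle,\qquad w=z-\zeta,\qquad M_{jk}=\langle w^j\bar w^k\rangle . \]
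Then $M_{11}=R^2$ and $|M_{20}|=\Lambda_1-\Lambda_2$.

Let $v$ be a polynomial, and let $f_\eps(z)=z+\eps v(z)+O(\eps^2)$ be holomorphic in $z$ and in the complex parameter $\eps$. For a function $H$ of the loop, set
\[ \delta_vH=\p_\eps\,H(f_\eps(\eta))\big|_{\eps=0},\qquad \p_\eps=\tfrac12(\p_{\Re\eps}-i\,\p_{\Im\eps}). \]
This is complex linear in $v$. When we write $v=w^n$, the center $\zeta$ is held at its value for $\eta$. The covariance of $m_\eta$ gives, for a fixed smooth function $g$,
\begin{equation}\label{varavg}
\delta_v\langle g\rangle=\langle v\,\p g\rangle+\frac d2\big(\langle v'g\rangle-\langle v'\rangle\langle g\rangle\big),\qquad
\delta_vs=\frac12\langle v'\rangle .
\end{equation}
In particular,
\begin{equation}\label{varcenter}
\delta_{w^2}\zeta=(1+d)M_{20},\qquad \delta_{w^2}\bar\zeta=d\,M_{11},\qquad \delta_{w^2}s=0 .
\end{equation}
Since $\rho$ is the unique maximizer of $\iint\log|z-z'|$, we also have the classical variation of capacity,
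\begin{equation}\label{varcap}
\delta_v\log\cp=\frac12\iint\frac{v(z)-v(z')}{z-z'}\,\rho(dz)\,\rho(dz') .
\end{equation}

\begin{lemma}\label{omegalemma}
We have $\delta_{w^2}\log\cp=\omega-\zeta$ and $\delta_{w^2}\bar\omega=\cp^2$.
\end{lemma}

\begin{proof}
The first formula is a case of~(\ref{varcap}). For the second, translate so that $\zeta=0$ and use the group $f_\eps(z)=z/(1-\eps z)$. Let $\psi$ map the unbounded component of $\C\setminus\eta$ onto $\Disk$ with $\psi(\infty)=0$, and let $\Phi(\eps)=\psi(1/\eps)$. Since $1/f_\eps(z)=1/z-\eps$,
\[ u(\eps):=\log\cp(f_\eps(\eta))=\log\frac{|\Phi'(\eps)|}{1-|\Phi(\eps)|^2} . \]
By~(\ref{varcap}) and the group property, $\p u(\eps)=\omega(f_\eps(\eta))$. Hence $\delta_{w^2}\bar\omega=\p\bar\p u(0)=|\Phi'(0)|^2=\cp^2$.
\end{proof}

The test functions that we use have the form
\begin{equation}\label{test}
H=G\,\chi(s)\,\theta(\log\cp-s),\qquad \chi,\theta\in C_c^\infty(\R),
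\end{equation}
where $G$ is either $\bar\omega-\bar\zeta$ or one of the $M_{jk}$.

\begin{proposition}[Integration by Parts]\label{ibp}
For every $\kappa$ and every $H$ as in~(\ref{test}),
\begin{equation}\label{ibp2}
\nu[\delta_{w^2}H]=0 .
\end{equation}
If $\lambda=0$ and $G=M_{jk}$, then also
\begin{equation}\label{ibp3}
\nu[\delta_{w^3}H]=3(1+d)\,\nu[M_{20}\,H] .
\end{equation}
\end{proposition}

\begin{proof}
Let $\varphi$ be a smooth, compactly supported, radial function with integral one, and put $\Psi=\varphi(\zeta)H$. On the support of $\Psi$ the loop lies in a fixed disk, and $\cp$ and $\ell$ are bounded away from $0$ and $\infty$. Such loops have finite $\mu$ measure because $|P|<\infty$. Let $D$ be a concentric disk of twice the radius.

Take $f_\eps(z)=z/(1-\eps z)$, or, in the case of~(\ref{ibp3}), $f_\eps(z)=z+\eps z^3$. For small $\eps$ the map $f_\eps$ is conformal on $D$, and
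\[ \mu[\Psi(f_\eps(\eta));\,\eta\subset D]=\mu[\Psi] . \]
For the first family this is M\"obius invariance. For the second it is the boundary perturbation rule, in which the loop term is absent when $\lambda=0$.

The integrand is Lipschitz in $\eps$, uniformly in $\eta$. For the averages this is clear. For $\log\cp$ it holds because $f_\eps$ distorts distances in $D$ by a factor $1+O(|\eps|)$. For $\omega$ it follows from the formula for $u$ above and the distortion theorem. Dominated convergence gives $\mu[\delta_{z^n}\Psi]=0$, with $n=2$ or $3$ respectively.

Now write $\mu=d^2\zeta\times\nu$ and expand $z^n=(\zeta+w)^n$. The functions $\delta_{w^j}H$, $\delta_{w^j}\zeta$ and $\delta_{w^j}\bar\zeta$ are translation invariant. Moreover $\delta_1\zeta=1$, while $\delta_1H$, $\delta_1\bar\zeta$, $\delta_w\zeta$ and $\delta_w\bar\zeta$ vanish. In
\[ \delta_{z^n}\Psi=\varphi\,\delta_{z^n}H+H\,\big(\p\varphi\;\delta_{z^n}\zeta+\bar\p\varphi\;\delta_{z^n}\bar\zeta\big), \]
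we integrate over $\zeta$ first. Among the integrals of $\zeta^j\varphi$, $\zeta^j\p\varphi$ and $\zeta^j\bar\p\varphi$ with $j\ge0$, the only non-zero ones are $\int\varphi=1$ and $\int\zeta\,\p\varphi=-1$. What remains is $\delta_{w^2}H$ if $n=2$, and $\delta_{w^3}H-3H\,\delta_{w^2}\zeta$ if $n=3$. The result follows from~(\ref{varcenter}).
\end{proof}

\subsection{Cardy's formula}

\begin{theorem}\label{cardythm}
For $0<\kappa<8$, the $\SLE_\kappa$ loop of length one satisfies
\[ \E[\cp^2]=d\;\E[R^2]\qquad\text{and}\qquad \frac{\E[A]}{\E[R^2]}=\frac{\pi\,(8+\kappa)}{2\,(4+\kappa)} . \]
\end{theorem}

\begin{proof}
Apply~(\ref{ibp2}) with $G=\bar\omega-\bar\zeta$. By~(\ref{varcenter}) and Lemma~\ref{omegalemma},
\[ \nu\Big[\chi(s)\,\big\{(\cp^2-d\,R^2)\,\theta+|\omega-\zeta|^2\,\theta'\big\}\Big]=0, \]
where $\theta$ and $\theta'$ are evaluated at $\log\cp-s$. Choose $\theta$ with $\theta(0)=1$, replace it by $\theta(\cdot/N)$, and let $N\to\infty$. The integrand is bounded by a multiple of $\cp^2|\chi(s)|$, which is integrable by~(\ref{scaling}). Hence $|P|=d\,P[R^2]$, which is the first assertion. Proposition~\ref{areaprop} now gives
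\[ \frac{\E[A]}{\E[R^2]}=\frac{P[A]}{P[R^2]}=\frac{4\pi d}{4+\kappa} .\qedhere \]
\end{proof}

\begin{remark}
Some values are given in the following table. The last column uses the filled area $A^*$ and comes from~(\ref{filled}).
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|l|c|c|}\hline
$\kappa$ & associated model & $\E[A]/\E[R^2]$ & $\E[A^*]/\E[R^2]$\\ \hline\hline
$2$ & loop-erased walk & $5\pi/6$ & $5\pi/6$\\ \hline
$8/3$ & self-avoiding polygon & $4\pi/5$ & $4\pi/5$\\ \hline
$3$ & Ising interface & $11\pi/14$ & $11\pi/14$\\ \hline
$4$ & level line & $3\pi/4$ & $3\pi/4$\\ \hline
$6$ & percolation interface & $7\pi/10$ & $21\pi/20$\\ \hline
\end{tabular}
\end{center}
\end{remark}

\begin{remark}
The identity $\E[\cp^2]=d\,\E[R^2]$ used only M\"obius invariance, the covariance of $m_\eta$, and $|P|<\infty$. So it also holds for the Brownian loop with its occupation measure, where $d=2$. The loop of duration one has $\E[R^2]=1/6$, and hence $\E[\cp^2]=1/3$. Its outer boundary gives the $\SLE_{8/3}$ loop measure~\cite{Werner}, so Proposition~\ref{areaprop} says that its mean filled area is $(3\pi/5)/3=\pi/5$. This agrees with~\cite{GT}, where the value was found by a different method.
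\end{remark}

\subsection{A sum rule for $\CLE$}

For $8/3<\kappa<8$, the intensity of the loops of the nested whole-plane $\CLE_\kappa$ is a multiple of $\mu$~\cite{ACSW}. Normalize $\mu$ to be this intensity. Let $n=-2\cos(4\pi/\kappa)$ be the loop weight and $c=-2\lambda$ the central charge.

\begin{proposition}
With this normalization, for every $F\ge0$,
\[ \nu[R^2\,F(\ell)]=\frac{(16-\kappa^2)\cot(4\pi/\kappa)}{16\,\pi^2d^2}\int_0^\infty F(\ell)\,\frac{d\ell}{\ell} . \]
The constant equals $n\,(dc/dn)/(6\pi d^2)$, and is defined by continuity at $\kappa=4$.
\end{proposition}

\begin{proof}
By~(\ref{scaling}), the constant is $P[R^2]/d$. By Theorem~\ref{cardythm}, this equals $(4+\kappa)P[A]/(4\pi d^2)$. Now $P[A]$ is the mean number of loops that wind about the origin per unit of logarithmic scale. It is the reciprocal of the mean increment of the logarithm of the conformal radius between successive such loops. By~\cite{SSW} it equals $(4-\kappa)\cot(4\pi/\kappa)/(4\pi)$. The second form follows by differentiating $c=13-24/\kappa-3\kappa/2$ and $n$ with respect to $\kappa$.
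\end{proof}

\begin{remark}
As $\kappa\downarrow8/3$, the constant divided by $n$ tends to $5/(32\pi^2)$. This is the amplitude that Cardy and Guttmann~\cite{CG} obtained for self-avoiding polygons from the $c$-theorem.
\end{remark}

\section{The asphericity}

Fourth moments, unlike second moments, are sensitive to loops that are short compared with their diameter. We begin with a bound.

\begin{lemma}\label{momentlemma}
For $0<\kappa<8$, we have $\E[\diam^4]<\infty$.
\end{lemma}

\begin{proof}
We use the following estimate from~\cite{Zholder}; see also~\cite{HY}. Run the first path of $\mu^\#(0,\infty)$ in the natural parametrization. Then its diameter at time one has finite moments of all positive orders. By scaling, the length that it accumulates before leaving a disk about $0$ has finite moments of all negative orders. A M\"obius map shows that the same is true of the length $Z$ of the first path of $\mu^\#(0,1)$.

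For $x,y\in\eta$, let $\ell_{xy}$ be the length of the arc from $x$ to $y$. Parametrize $\eta$ by length. If $1\le\ell\le2$, then the Sobolev embedding of $W^{1/2,4}$ into the continuous functions on the circle gives
\[ \diam^4\le C\iint\frac{|x-y|^4}{\ell_{xy}^{\,3}}\,m_\eta(dx)\,m_\eta(dy) . \]
Under $\mu^\#(0,y)$, the length $\ell_{0y}$ has the law of $|y|^dZ$. So~(\ref{twopath}) yields
\[ \nu[\diam^4;\,1\le\ell\le2]\le C\,E\Big[Z^{-3}\int_{|y|^dZ\le2}|y|^{-d}\,d^2y\Big]=C'\,E[Z^{-2-2/d}]<\infty . \]
The lemma follows from~(\ref{scaling}).
\end{proof}

\begin{theorem}\label{asphthm}
Let $\kappa=8/3$ or $\kappa=6$. The $\SLE_\kappa$ loop of length one satisfies
\[ \frac{\E[(\Lambda_1-\Lambda_2)^2]}{\E[R^4]}=\frac{d^2}{(d+1)(d+2)},\qquad
\frac{\E\big[\langle|z-\zeta|^4\rangle\big]}{\E[R^4]}=\frac{d\,(3d+4)}{(d+1)(d+2)} . \]
These ratios are $8/35$ and $48/35$ for $\kappa=8/3$, and $49/165$ and $259/165$ for $\kappa=6$.
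\end{theorem}

\begin{proof}
Put $V=M_{22}-|M_{20}|^2$. We apply~(\ref{ibp2}) with $G=M_{12}$ and~(\ref{ibp3}) with $G=M_{02}$.

In both identities, replace $\theta$ by $\theta(\cdot/N)$, where $\theta(0)=1$, and let $N\to\infty$. By~(\ref{varavg}) and~(\ref{varcap}), every term is bounded by a multiple of $\diam^4(|\chi|+|\chi'|)(s)$. This is integrable by Lemma~\ref{momentlemma}. Hence the terms containing $\theta'$ disappear, and we may take $H=G\,\chi(s)$.

For the first identity, (\ref{varavg}) and~(\ref{varcenter}) give
\begin{align*}
\delta_{w^2}M_{12}&=(1+d)M_{22}-M_{02}\,\delta_{w^2}\zeta-2M_{11}\,\delta_{w^2}\bar\zeta\\
&=(1+d)\,V-2d\,R^4 .
\end{align*}
Since $\delta_{w^2}s=0$, we conclude that
\begin{equation}\label{eqone}
(1+d)\,\E[V]=2d\;\E[R^4] .
\end{equation}

For the second, the motion of the center does not contribute because $M_{01}=0$. So
\[ \delta_{w^3}M_{02}=\frac{3d}2\,V,\qquad \delta_{w^3}s=\frac32\,M_{20}, \]
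and~(\ref{ibp3}) becomes
\[ \nu\Big[\frac{3d}2\,V\,\chi(s)+\frac32\,|M_{20}|^2\,\chi'(s)\Big]=3(1+d)\,\nu\big[|M_{20}|^2\,\chi(s)\big] . \]
We use~(\ref{scaling}) with $j=4$, together with $\int\chi'e^{2s}ds=-2\int\chi e^{2s}ds$. The result is
\begin{equation}\label{eqtwo}
d\;\E[V]=2(2+d)\,\E[|M_{20}|^2] .
\end{equation}
Solving~(\ref{eqone}) and~(\ref{eqtwo}) proves the theorem.
\end{proof}

\begin{remark}
For $d=2$ the two ratios are $1/3$ and $5/3$. These are the values that a Fourier expansion gives for the Brownian loop, whose measure also satisfies the boundary perturbation rule with $\lambda=0$.
\end{remark}

\begin{remark}
Equation~(\ref{eqone}) holds for every $\kappa$. If $\lambda\neq0$, the Brownian loop term contributes to~(\ref{ibp3}). We have not been able to evaluate that contribution at fixed length, so we do not know the asphericity for the other values of $\kappa$.
\end{remark}

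\section{Lattice loops}\label{latticesect}

We end with three conjectures, none of which is proved here. Each would follow from the argument above, given convergence of the lattice model with its counting measure and uniform control of the fourth moment of the diameter. Means are taken over configurations of size $N$, counted modulo translations, with $N\to\infty$.

\begin{itemize}
\item For uniform self-avoiding polygons with $N$ steps, the asphericity~(\ref{asph}) tends to $8/35$. Since polygons can be enumerated to considerable length, this offers a numerical test of conformal restriction.
\item For interfaces of length $N$ in critical percolation, it tends to $49/165$.
\item For critical percolation clusters with $N$ sites, it tends to $8281/25993$. This is~(\ref{asph}) with $d=91/48$; the derivation of~(\ref{eqone}) and~(\ref{eqtwo}) did not use the fact that $m_\eta$ is carried by a curve.
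\end{itemize}

\end{document}
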